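# Irrational Poincaré series in the smallest possible codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Poincaré series of a local ring is known to be rational in codepth at most 3, and for Gorenstein rings in codepth at most 4. We prove that both bounds are sharp. There are artinian rings in four variables, finite sets of points in $\mathbb P^4$, and artinian Gorenstein rings in five variables with transcendental Poincaré series. Moreover, each of these classes encodes the Hilbert series of every finitely presented connected graded algebra.

## 1. Introduction

Let $R$ be a commutative noetherian local ring, or a standard graded algebra, with residue field $k$. Its Poincaré series and Bass series are
$$P_R(t)=\sum_i\dim \operatorname{Tor}^R_i(k,k)\,t^i,\qquad I_R(t)=\sum_i\dim \operatorname{Ext}_R^i(k,R)\,t^i .$$
Its *codepth* is its embedding dimension minus its depth. We write $W(z)$ for the Hilbert series of a graded vector space $W$.

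Serre and Kaplansky asked whether $P_R$ is always rational. In terms of codepth, the best previous results are the following.

* $P_R$ is rational in codepth at most 3 (Weyman [We] in characteristic zero, Avramov–Kustin–Miller [AKM] in general). It is also rational for Gorenstein rings of codepth 4 (Jacobsson–Kustin–Miller [JKM]; see also [AKM]).
* Anick [An] found an artinian ring of embedding dimension 5 with transcendental Poincaré series.
* Bøgvad [Bø] found an artinian Gorenstein example of embedding dimension 12. Löfwall, Lundqvist and Roos [LLR] lowered this to 11, and suggested that their example might be the smallest possible.

Roos [Ro] studied the parallel question for the skew-commutative Gorenstein rings that arise as cohomology rings of 3-manifolds. He found transcendental examples with 12 generators and asked how few generators suffice.

In the commutative case these results leave open codepth 4, and Gorenstein codepth 5 through 10. We settle all of these cases.

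Let $N$ be a finitely presented connected graded associative $k$-algebra. Say that a series $P(t)$ *encodes* $N$ if
$$1/P(t)=a_0(t)+a_1(t)\,N(t^3)\qquad\text{with } a_0,a_1\in\mathbb Q(t),\ a_1\neq0 .$$

**Theorem 1.** *Let $k$ be a field and $N$ a finitely presented connected graded $k$-algebra. Each of the following classes contains a standard graded $k$-algebra whose Poincaré series encodes $N$:*

(a) *artinian quotients of $k[x_1,\dots,x_4]$;*

(b) *if $k$ is infinite, homogeneous coordinate rings of finite reduced subschemes of $\mathbb P^4_k$;*

(c) *if $k$ is infinite, artinian Gorenstein quotients of $k[x_0,\dots,x_4]$.*

*In particular, each class contains rings with transcendental Poincaré series.*

Tensoring with $k[x]/(x^2)$ raises the codepth by one, preserves the Gorenstein property, and divides the Poincaré series by $1-t$. Together with the known rationality theorems this gives:

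**Corollary 2.** *All local rings of codepth $c$ have rational Poincaré series if and only if $c\le3$. All Gorenstein local rings of codepth $c$ have rational Poincaré series if and only if $c\le 4$.*

The main new ingredient is a realization theorem for Koszul homology. It plays the role that Sullivan's realization of cubic forms by 3-manifolds plays in [Ro].

Call a finite-dimensional commutative graded algebra $A=k\oplus U\oplus C$ *short* if $U=A_1$, $C=A_2=U^2$, and there is a bilinear map $b\colon U\times U\to C$ with
$$uu'=b(u,u')+b(u',u).\tag{1}$$
Condition (1) is automatic in characteristic other than 2. For a graded vector space $V$, let $A\ltimes V$ be the algebra $A\oplus V$ in which $V$ annihilates $U\oplus C\oplus V$.

**Theorem 3.** *For every short algebra $A$ there is a graded artinian quotient of $k[x_1,\dots,x_4]$ whose Koszul complex is quasi-isomorphic, as a dg algebra, to $A\ltimes V$ for some $V$. Here $U$ and $C$ lie in homological degrees 2 and 4.*

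Thus, in characteristic other than 2, every system of quadratic forms occurs as the nontrivial part of the Koszul homology algebra in codepth 4. In codepth 3, by contrast, there are only finitely many such algebras of each dimension [We, AKM].

Sections 2–4 prove Theorem 3 and Theorem 1(a). Section 5 realizes short algebras by points in $\mathbb P^4$, and Section 6 deduces the Gorenstein case. Our rings have large socle degree, and we make no claim about the minimal first Betti number in Roos's 3-manifold problem.

## 2. From Koszul homology to Poincaré series

Let $A=k\oplus U\oplus C$ be short. Its quadratic dual is $A^!=T(U^*)/(C^*)$, where $C^*\subset U^*\otimes U^*$ via the dual of the multiplication. We use two standard facts, both recalled in [Ro, §§2–3].

**(F1)** $A^!$ is the sub-Hopf algebra of $\operatorname{Ext}_A(k,k)$ generated by $\operatorname{Ext}^1$ [Lö]. Hence $\operatorname{Ext}_A(k,k)$ is free over $A^!$ on either side [MM].

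**(F2)** Löfwall's formula [Lö]: the series $P_A(x,y)=\sum\dim\operatorname{Tor}^A_{i,j}(k,k)x^iy^j$ satisfies
$$\frac1{P_A(x,y)}=\frac{1+1/x}{A^!(xy)}-\frac{A(-xy)}x .$$

Call $A$ *deep* if the complex
$$0\to A^!\to U\otimes A^!\to C\otimes A^!,\tag{2}$$
given by multiplication by the canonical element of $U\otimes U^*$, is exact at its first two nonzero terms.

Let $R$ be a standard graded artinian algebra of embedding dimension 4. Let $K$ be its Koszul complex and $H=H(K)$. Write $H_{i,j}$ for the part of homological degree $i$ and internal degree $j$, and put $H_+=\bigoplus_{i>0}H_i$. We say that $R$ *realizes* $A$ if:

**(R1)** For some $\delta>0$, the space $H_+$ is concentrated in internal degrees $\delta\le j<3\delta$.

**(R2)** There are an embedding $C\subset H_4$ and a linear surjection $\pi\colon H_+\to U$, vanishing on $H_i$ for $i\ne2$, such that $hh'=\pi(h)\pi(h')$ for all $h,h'\in H_+$.

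Given (R2), choose a section of $\pi$ with image in $H_2$, and a complement $V$ of $C$ in $\ker\pi$ that is graded by homological degree. Then $H\cong A\ltimes V$.

**Proposition 4.** *Suppose that $R$ realizes $A$, and put $p(t)=P_R(t)/(1+t)^4$. Then $K$ is quasi-isomorphic to $A\ltimes V$, and*
$$\frac1{p(t)}=\frac{1+1/t}{A^!(t^3)}-\frac{A(-t^3)}t-tV(t).\tag{3}$$
*If $A$ is deep, then also*
$$I_R(t)=p(t)\,\bigl(t^4V(1/t)+t^6A(-t^{-3})\bigr).\tag{4}$$

*Proof.* Apply Kadeishvili's transfer theorem [Ka] to the augmentation ideal of $K$. It gives an $A_\infty$-structure on $H_+$ that is quasi-isomorphic to this ideal, extends the usual product, and preserves internal degrees. Operations with at least three inputs land in internal degrees at least $3\delta$, so they vanish by (R1). Applying the cobar-bar construction, we find that $K$ and $H$ are linked by quasi-isomorphisms of augmented dg algebras.

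The series $P_R$ is $(1+t)^4$ times the series of $\operatorname{Ext}_K(k,k)$, and $I_R$ is $t^4$ times the series of $\operatorname{Ext}_K(k,K)$. These formulas are due to Avramov and to Avramov–Foxby–Lescot; see [Av2, end of §1]. Both Ext spaces are invariant under quasi-isomorphisms. So $p$ is the series of $E=\operatorname{Ext}_H(k,k)$, and $t^{-4}I_R$ is the series of $\operatorname{Ext}_H(k,H)$, both taken in total cohomological degree.

Let $\Omega_H$ be the dual of the bar construction of $H$. It is the free algebra on the shifted dual of $H_+$, with differential dual to the multiplication. Since $H=A\ltimes V$, it is the free product of $\Omega_A$ and a free algebra $\Theta$ with zero differential, whose generators have series $tV(t)$. Hence $E$ is the free product of $\Theta$ and $E_A=\operatorname{Ext}_A(k,k)$, where $\operatorname{Ext}_A^{i,j}$ has total degree $i+2j$. Therefore
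$$1/p(t)=1/P_A(t,t^2)-tV(t),$$
and (F2) gives (3).

Next, $\operatorname{Ext}_H(k,H)$ is the cohomology of $H\otimes\Omega_H$, with the differential twisted by the canonical element. Filter this complex by $H\supset H_+\supset C$. The first page of the spectral sequence is
$$E\to (U\oplus V)\otimes E\to C\otimes E .$$
It has $V\otimes E$ as a subcomplex, and the quotient complex is (2) tensored over $A^!$ with $E$. The algebra $E$ is free over $E_A$, hence over $A^!$ by (F1).

If $A$ is deep, the second page therefore consists of $0$ on the left, $V\otimes E$ in the middle, and a cokernel on the right. No further differential can be nonzero. The space $H_i\otimes E^j$ has degree $j-i$, and the differential has degree 1. So the middle term has series $V(1/t)\,p$, and the cokernel has series $(t^{-4}\dim C-t^{-1}\dim U+t^2)\,p$. Adding these and multiplying by $t^4$ gives (4). ∎

## 3. An explicit ring in four variables

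Let $A$ be short, let $b$ be as in (1), and let $u_1,\dots,u_m$ be a basis of $U$. Put $Q=k[x_1,\dots,x_4]$ and $e=6m+2$. For $r\in\mathbb Z/4$ and $1\le i\le m$, set
$$w_{r,i}=x_r^{3i}x_{r+1}^{\,e-3i},\qquad f_{r,i}=x_{r-1}w_{r-1,i}-x_{r+1}w_{r,i}.$$
Call the $m^2$ distinct monomials $w_{1,i}w_{3,j}$ *special*. Define a linear surjection $\Phi\colon Q_{2e}\to C$ by $\Phi(w_{1,i}w_{3,j})=b(u_i,u_j)$, and by $\Phi=0$ on all other monomials. Put
$$I=(f_{r,i})_{r,i}+(\ker\Phi)+Q_{\ge 2e+1},\qquad R=Q/I.$$

**Proposition 5.** *The ring $R$ realizes $A$.*

*Proof.* Call a monomial *dead* if it divides no special monomial. The following monomials are dead:
$$w_{2,i},\qquad w_{4,i},\qquad w^+_{r,i}=w_{r,i}\,x_r/x_{r+1},\qquad w^-_{r,i}=w_{r,i}\,x_{r+1}/x_r .$$
Indeed, for $r=2,4$ the exponent of $x_{r+1}$ exceeds $3m$. For $r=1,3$, the monomial $w^\pm_{r,i}$ has degree $e$ in $x_r,x_{r+1}$, and its exponent of $x_r$ is not divisible by 3.

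We have $f_{r,i}=x_r(w^+_{r-1,i}-w^-_{r,i})$. So $\Phi$ kills all multiples of the $f_{r,i}$ in degree $2e$, and it identifies $R_{2e}$ with $C$. Dead monomials of degree $e$ annihilate $R_{\ge e}$.

The ideal $I$ begins in degree $e+1$, so $H_+$ is spanned by classes of cycles with coefficients in $R_{\ge e}$. Its internal degrees lie between $e+1$ and $2e+4$. Hence (R1) holds with $\delta=e+1$. Since $R_{2e+1}=0$, two homogeneous classes in $H_+$ can have a nonzero product only if both have coefficients in $R_e$.

Let $T_r\in K_1$ be the generators with $\partial T_r=x_r$. The space $H_{1,e+1}\cong I_{e+1}$ is spanned by the classes of $(w^+_{r-1,i}-w^-_{r,i})T_r$. These have dead coefficients, so they annihilate $H_+$. As $H_i=0$ for $i>4$, only products of two classes in $H_{2,e+2}$ remain.

Lifting a cycle to $Q$ and applying $\partial$ identifies $H_{2,e+2}$ with the space of linear syzygies $\sum\ell_{r,i}f_{r,i}=0$. Each of the $8m$ monomials $x_rw_{r,i}$ and $x_{r+1}w_{r,i}$ occurs in exactly one of the $f$'s. Two of these monomials have a common multiple of degree $e+2$ only if they come from the same $w_{r,i}$, and that multiple is $x_rx_{r+1}w_{r,i}$. Hence in any linear syzygy $\ell_{r,i}=c_{r,i}x_r$, with scalars satisfying $c_{r,i}=c_{r+1,i}$.

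The elements
$$z_i=\sum_{r}w_{r,i}\,T_rT_{r+1}$$
satisfy $\partial z_i=\sum_rf_{r,i}T_r$ over $Q$. Their classes therefore form a basis of $H_{2,e+2}$. Since $w_{2,i}$ and $w_{4,i}$ are dead, (1) gives
$$z_iz_j=(w_{1,i}w_{3,j}+w_{1,j}w_{3,i})\,T_1T_2T_3T_4=(u_iu_j)\,T_1T_2T_3T_4 .$$
Finally $C\,T_1T_2T_3T_4\subset H_4$, because $C=R_{2e}$ lies in the socle and $K_5=0$. So (R2) holds, with $\pi[z_i]=u_i$ and $\pi=0$ in all other bidegrees. ∎

Propositions 4 and 5 prove Theorem 3.

## 4. Encoding a Hilbert series in a short algebra

Steps 2 and 3 below adapt constructions of Löfwall–Roos [LR] and Jacobsson [Ja]; see also [AG]. We give the proof because we need condition (1) and deepness.

**Proposition 6.** *For every finitely presented connected graded algebra $N$ there is a deep short algebra $A$, with $\dim U\ge3$ and $C\neq0$, such that*
$$1/A^!(z)=\mu_0(z)+\mu_1(z)N(z)$$
*for Laurent polynomials $\mu_0,\mu_1$ over $\mathbb Z$ with $\mu_1\ne0$.*

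*Proof.* **Step 1: we may assume that $N$ is generated in degree 1.** Replace each generator $c$, of degree $d_c$, by a word $c_1\cdots c_{d_c}$ in new letters of degree 1. Impose the old relations, and kill every two-letter word not of the form $c_ic_{i+1}$ or $c_{d_c}c'_1$.

Apart from the finitely many words $c_i\cdots c_j$ with $1<i\le j<d_c$, each word avoiding the killed pairs factors uniquely into three possibly empty parts: a proper suffix of a generator, a word in the old generators, and a proper prefix of a generator. The old relations act only on the middle part. So the new Hilbert series differs by a polynomial from
$$\Bigl(1+\sum_c(z+\dots+z^{d_c-1})\Bigr)^2N(z).$$

**Step 2: a linearly presented module.** Write $N$ as a quotient of $T(L)$ by relations of degree at most $r$, where $r\ge1$ and $d=\dim L\geq1$. Let $M=N_{\ge r}$, regraded so that $M_1=N_r$.

As a $T(L)$-bimodule, $T(L)_{\ge r}$ is presented by generators $[w]$, one for each word of length $r$, and relations $v[w'v']=[vw']v'$, where $v,v'$ are letters and $w'$ has length $r-1$. The kernel of $T(L)_{\ge r}\to N_{\ge r}$ is generated in degree $r$. Thus the bimodule $M$ has generators $M_1$ and only linear relations.

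Let $\Lambda=T(L)\otimes T(L)$ be the tensor product with the sign rule, so that the two copies of $L$ anticommute. Let $v$ in the first copy act on $M$ by $x\mapsto vx$, and let $v$ in the second copy act by $x\mapsto(-1)^{|x|}xv$. Then $M$ is a left $\Lambda$-module with generators $M_1$ and linear relations.

**Step 3: a quadratic algebra.** The algebra $\Lambda$ is a graded Hopf algebra with $\Lambda_1$ primitive. It acts on $T(M)$, with $\Lambda_1$ acting by odd derivations. Let $B_0$ be the smash product. Its underlying space is $T(M)\otimes\Lambda$, so
$$1/B_0(z)=(1-dz)^2\,(1-M(z)),\qquad M(z)=z^{1-r}N_{\ge r}(z).$$
It is generated by $T(M)$ and $\Lambda$, subject to $[\lambda,x]=\lambda\cdot x$ for $\lambda\in\Lambda_1$ and $x\in M$. Brackets denote graded commutators.

Let $B'$ be the algebra generated by $\Lambda_1\oplus M_1$, subject to the relations of $\Lambda$ and to $\sum[\lambda_i,x_i]=0$ for each linear relation $\sum\lambda_i\cdot x_i=0$ of $M$. Graded commutators make $B'$ a $\Lambda$-module, and $M_1\to B'$ extends to a $\Lambda$-linear map $M\to B'$. This yields an inverse of the evident map $B'\to B_0$. Hence $B_0$ is quadratic, and its relations are linear combinations of tensors $v\otimes v'+v'\otimes v$.

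**Step 4: the algebra $A$.** Put $B=B_0\otimes k[\xi]\otimes k[\eta]$, with $\xi,\eta$ of degree 1, again using the sign rule. Its space of quadratic relations $\mathcal R\subset B_1\otimes B_1$ lies in the image of $1+\mathrm{flip}$.

Let $U=B_1^*$ and $C=\mathcal R^*$, with product $U\otimes U\to C$ given by restriction. Lift the inclusion of $\mathcal R$ through $1+\mathrm{flip}$. The dual of this lift is a map $b$ satisfying (1). So $A$ is short, $\dim U\geq3$, $C\neq0$, and $A^!=B$. Moreover
$$1/A^!(z)=(1-z)^2(1-dz)^2(1-M(z)),$$
which has the required form.

It remains to show that $A$ is deep. The complex (2) consists of positions $0,1,2$ of the complex $B^!\otimes B$, whose differential is multiplication by the canonical element. That complex is the tensor product of the corresponding complexes for $B_0$, $k[\xi]$ and $k[\eta]$. The complex for $k[\xi]$ is the injection $\xi\colon k[\xi]\to k[\xi]$, which has cohomology only in position 1, and likewise for $k[\eta]$. By the Künneth formula, $B^!\otimes B$ has no cohomology in positions 0 and 1. ∎

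**Proof of Theorem 1(a).** Apply Proposition 5 to this algebra $A$ and use (3). ∎

For the last sentence of Theorem 1 we need one algebra $N$ with transcendental series. The following variant of Shearer's example [Sh] works over every field:
$$N=k\langle x,y,c\rangle/(xc-cx,\ xyx-yc,\ y^2),\qquad \deg x=\deg y=1,\quad\deg c=2 .$$

Modulo the first relation, a word with $m$ letters $y$ is a commutative monomial in $x_0,c_0,\dots,x_m,c_m$, where the index counts the preceding $y$'s. The second relation says that $c_i=x_{i-1}x_i$ for $i\ge1$. So the classes of words under these two relations correspond to the monomials $c_0^ax_0^{n_0}\cdots x_m^{n_m}$.

Such a class contains a word with a factor $y^2$ exactly when, for some $1\le i<m$, it can be written without $x_i$ and $c_i$. This happens exactly when $n_i\le n_{i+1}$. The surviving classes therefore have $n_1>\dots>n_m\ge0$, and
$$N(z)=\frac1{(1-z)(1-z^2)}\prod_{j\ge1}(1+z^j).$$
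This series has radius of convergence 1, and its integer coefficients grow faster than any polynomial. So it is not rational, and by Fatou's theorem it is transcendental.

## 5. Realization by points in $\mathbb P^4$

From now on $k$ is infinite and $Q=k[x_0,\dots,x_4]$. For a graded $Q$-module $M$ we write $H(M)=\operatorname{Tor}^Q(M,k)$.

**Proposition 7.** *Let $A$ be short, with $\dim U\ge3$ and $C\ne0$. There is a finite reduced subscheme $X\subset\mathbb P^4_k$, with homogeneous coordinate ring $S$, such that $S/\ell S$ realizes $A$ for every linear nonzerodivisor $\ell$.*

We start from an intersection of two codimension two schemes, whose Koszul homology carries a universal pairing $W\times W\to W\otimes W$. Removing points reduces the target to $C$. Adding points then cuts the source $W\oplus W$ down to $U$.

### Step 1. Linear algebra

Let $u_1,\dots,u_m$ and $\theta_1,\dots,\theta_r$ be bases of $U$ and $C$. Put $n=mr\ge3$ and
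$$W=\Bigl\{a\in k^{n+1}:\ \sum_{i=0}^n a_i=0\Bigr\}.$$
A *root* is a difference $\varepsilon_i-\varepsilon_j$ of distinct standard basis vectors. A *root tensor* is a tensor product of two roots.

Relabel the basis $\varepsilon_1-\varepsilon_0,\dots,\varepsilon_n-\varepsilon_0$ of $W$ as $e_{\rho,i}$, with $1\le\rho\le r$ and $1\le i\le m$. Define a surjection $\Psi\colon W\otimes W\to C$ by
$$\Psi(e_{\rho,i}\otimes e_{\rho',j})=\begin{cases}\theta_\rho&\text{if }\rho=\rho'\text{ and }i\le j,\\0&\text{otherwise.}\end{cases}$$
Its kernel is spanned by the basis tensors mapping to zero, together with
$$(e_{\rho,i}-e_{\rho,1})\otimes e_{\rho,j}\quad(1<i\le j),\qquad e_{\rho,1}\otimes(e_{\rho,j}-e_{\rho,1})\quad(j>1).$$
So $\ker\Psi$ has a basis $\mathcal B$ consisting of root tensors.

Define $\alpha\colon U\to W$ by $\alpha(u_i)=\sum_\rho e_{\rho,i}$. The triangular matrix of ones is invertible, so there is a linear map $\beta\colon U\to W$ with
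$$\Psi(\alpha(u)\otimes\beta(u'))=b(u,u').\tag{5}$$
We regard $U$ as a subspace of $W\oplus W$ via $(\alpha,\beta)$.

### Step 2. Choice of forms

We shall choose forms $y_0,\dots,y_n,y'_0,\dots,y'_n$ of a large degree $q$, with prescribed behaviour on some lines and at some points.

Choose linear functionals $\varphi_1,\dots,\varphi_{2n+2}$ on $W\oplus W$, not necessarily independent, whose common kernel is $U$. For $(c,c')\in(k^\times)^{n+1}\times(k^\times)^{n+1}$, put
$$\gamma_i=\prod_{j\ne i}c_j,\qquad\gamma'_i=\prod_{j\ne i}c'_j.$$
These $2n+2$ monomials are linearly independent functions. So we can choose one pair $(c,c')$ for each $\lambda=1,\dots,2n+2$ in such a way that the resulting vectors $(\gamma,\gamma')$ form a basis of $k^{2n+2}$. We suppress $\lambda$ from this notation.

For each $\lambda$, choose $v,v'\in k^{n+1}$ with
$$\varphi_\lambda(a,a')=\sum_i a_i\gamma_iv_i+\sum_i a'_i\gamma'_iv'_i .$$
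The product $\gamma'_ic'_i$ does not depend on $i$, so adding a multiple of $c'$ to $v'$ does not change this functional. We may therefore assume that $v_i/c_i\ne v'_j/c'_j$ for all $i,j$.

Choose pairwise disjoint $k$-rational lines $L_\lambda\subset\mathbb P^4$, and distinct $k$-points $p_\sigma$, for $\sigma\in\mathcal B$, off these lines. Let $Z$ be the union of the lines and the first-order neighbourhoods of the points. Take $q\ge2$ so large that $Q_q\to H^0(\mathcal O_Z(q))$ is onto and $I(Z)$ is generated in degrees less than $q$. We prescribe the forms on $Z$ as follows.

* On $L_\lambda$, fix coprime binary forms $f,h$ of degree $q$, where $f$ has $q$ distinct $k$-rational zeros. Require
$$y_i|_{L_\lambda}=c_ih+v_if,\qquad y'_i|_{L_\lambda}=c'_ih+v'_if.\tag{6}$$
Then no $y_i$ has a common zero with a $y'_j$ on $L_\lambda$.
* For $\sigma=(\varepsilon_i-\varepsilon_j)\otimes(\varepsilon_{i'}-\varepsilon_{j'})$, require that $y_i,y_j,y'_{i'},y'_{j'}$ vanish at $p_\sigma$ with independent differentials, and that the other forms do not vanish there.

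The tuples of forms with a fixed such restriction to $Z$ form an affine space. At each geometric point outside $Z$, the forms in $I(Z)_q$ span all 1-jets. At such a point, each of the following is therefore a condition of codimension 5 on the tuple: five of the forms vanish, or four vanish with dependent differentials. Since $\dim\mathbb P^4=4$ and $k$ is infinite, we can choose the tuple so that neither happens anywhere outside $Z$.

### Step 3. The initial scheme

Put $g_i=\prod_{j\ne i}y_j$ and $g'_i=\prod_{j\ne i}y'_j$. Let
$$J=(g_0,\dots,g_n),\quad J'=(g'_0,\dots,g'_n),\quad S_0=Q/(J+J'),\quad X_0=\operatorname{Proj}S_0 .$$
At every geometric point of $X_0$, exactly two $y$'s and two $y'$'s vanish, they do so transversally, and they generate $J+J'$ locally. So $X_0$ is finite and reduced. In particular $J$ and $J'$ have height 2.

Set $\delta=nq$ and $D=2\delta+2q$. Since $n\geq 3$, we have $D<3\delta$. By the Hilbert–Burch theorem, $Q/J$ has the minimal resolution
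$$0\to W\otimes Q(-\delta-q)\to Q(-\delta)^{n+1}\to Q,$$
in which $a\in W$ maps to the syzygy $\sum a_iy_i[g_i]$. The same holds for $Q/J'$.

The tensor product of the two resolutions has length 4, and its homology is supported in codimension 4. By the acyclicity lemma it resolves $S_0$. So $S_0$ is Cohen–Macaulay, it is the coordinate ring of $X_0$, and $H(S_0)=H(Q/J)\otimes H(Q/J')$ as algebras. In particular:

1. $H_+(S_0)$ is concentrated in internal degrees from $\delta$ to $D$.
2. Its only components of internal degree less than $2\delta$ are $H_{1,\delta}=k^{2n+2}$ and $H_{2,\delta+q}=W\oplus W$.
3. $H_4(S_0)=W\otimes W$ lies in internal degree $D$, and the product on $W\oplus W$ is
$$(a,a')(\tilde a,\tilde a')=a\otimes\tilde a'+\tilde a\otimes a'.$$

### Step 4. Removing points

Let $\sigma=(\varepsilon_i-\varepsilon_j)\otimes(\varepsilon_{i'}-\varepsilon_{j'})\in\mathcal B$. The ideal $\mathfrak c=(y_i,y_j,y'_{i'},y'_{j'})$ is a complete intersection. Express its four generators in terms of four linear generators of $I(p_\sigma)$, and let $\Delta$ be the determinant of the coefficient matrix. It has degree $4q-4$, and $\Delta(p_\sigma)\ne0$ by transversality.

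Put $g_{ij}=\prod_{l\ne i,j}y_l$, define $g'_{i'j'}$ similarly, and set $s=D-4$. Note that $s\ge2\delta$. Consider the multiplication maps
$$(Q/I(p_\sigma))(-s)\xrightarrow{\ \Delta\ }(Q/\mathfrak c)(-2\delta+2q)\xrightarrow{\ g_{ij}g'_{i'j'}\ }S_0 .\tag{7}$$

The first map is lifted by the dual of the comparison map between the two Koszul resolutions. Hence it induces an isomorphism on $H_4$.

The second map is the tensor product of two maps, the first of which is $g_{ij}\colon Q/(y_i,y_j)\to Q/J$. This map lifts to resolutions by sending the Koszul generators for $y_i$ and $y_j$ to $[g_j]$ and $[g_i]$. The Koszul relation then goes to $y_i[g_i]-y_j[g_j]$, which is the syzygy $\varepsilon_i-\varepsilon_j$. It follows that the composite (7) has image $k\sigma$ on $H_4$.

The image of $1$ under (7) is killed by $I(p_\sigma)$ and is nonzero at $p_\sigma$. It therefore vanishes at all other points of $X_0$. So the maps (7) give an injection
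$$M=\bigoplus_{\sigma\in\mathcal B}(Q/I(p_\sigma))(-s)\hookrightarrow S_0 .$$

Put $S_1=S_0/M$. The map $H_4(M)\to H_4(S_0)$ is injective, with image $\ker\Psi$. Hence $H_5(S_1)=0$. So $S_1$ has positive depth, and it is the coordinate ring of $X_1=X_0\setminus\{p_\sigma:\sigma\in\mathcal B\}$.

The space $H(M)$ lies in internal degrees from $s$ to $D$. By the long exact sequence, statements 1 and 2 of Step 3 remain true for $S_1$. Moreover $C=(W\otimes W)/\ker\Psi$ embeds in $H_{4,D}(S_1)$. By statement 3, (5) and (1), the product in $H(S_1)$ of two elements $u,u'\in U\subset W\oplus W$ is
$$\Psi\bigl(\alpha(u)\otimes\beta(u')+\alpha(u')\otimes\beta(u)\bigr)=uu'\in C .\tag{8}$$

### Step 5. Adding points

Let $Y_\lambda\subset L_\lambda$ be the zero set of $f$. Its coordinate ring $O_\lambda$ is a complete intersection of type $(1,1,1,q)$. Let
$$X=X_1\cup\bigcup_\lambda Y_\lambda ,$$
and let $S$ be the coordinate ring of $X$.

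The submodule $M_\lambda=h^nO_\lambda\cong O_\lambda(-\delta)$ contains every element of $O_\lambda$ of degree at least $\delta+q-1$. By (6), the forms $g_i$ and $g'_i$ restrict on $Y_\lambda$ to $\gamma_ih^n$ and $\gamma'_ih^n$. Since $I(X_1)$ agrees with $J+J'$ in degrees less than $s$, restriction defines a map
$$I(X_1)\to M':=\bigoplus_\lambda M_\lambda .$$
By the choice of the vectors $(\gamma,\gamma')$, this map is bijective in degree $\delta$, and hence surjective. Its kernel is $I(X)$. Thus $I(X)_\delta=0$, and there are exact sequences
$$0\to I(X)\to I(X_1)\to M'\to0,\qquad 0\to M'\to S\to S_1\to0 .$$

The space $H(M')$ lies in internal degrees from $\delta$ to $\delta+q+3$, and $\delta+q+3<2\delta$. So $H_+(S)$ lies in internal degrees from $\delta$ to $D$, and the algebra map
$$\psi\colon H(S)\to H(S_1)$$
is bijective in internal degrees at least $2\delta$. In particular $C\subset H_4(S)$.

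We now compute the image of $H_+(S)$ in lower degrees. It is zero in bidegree $(1,\delta)$, because $I(X)_\delta=0$. In bidegree $(2,\delta+q)$ it is the kernel of
$$W\oplus W=H_{1,\delta+q}(I(X_1))\longrightarrow\bigoplus_\lambda H_{1,\delta+q}(M_\lambda)=\bigoplus_\lambda k\cdot f .$$
The syzygy $(a,a')$ maps to the following relation on the generator $h^n$ of $M_\lambda$:
$$\Bigl(\sum_i a_i\gamma_iy_i+\sum_i a'_i\gamma'_iy'_i\Bigr)\Big|_{L_\lambda}=\varphi_\lambda(a,a')\,f .$$
Here the coefficient of $h$ vanishes because $\gamma_ic_i$ and $\gamma'_ic'_i$ do not depend on $i$, and $\sum a_i=\sum a'_i=0$. The kernel is therefore $\bigcap_\lambda\ker\varphi_\lambda=U$.

Define $\pi\colon H_+(S)\to U$ to be $\psi$ in bidegree $(2,\delta+q)$ and zero in all other bidegrees. Take bihomogeneous classes $\zeta,\zeta'\in H_+(S)$. We claim that $\zeta\zeta'=\pi(\zeta)\pi(\zeta')$.

If one of the classes has internal degree at least $2\delta$, then both sides are zero, because $D<3\delta$. Otherwise $\psi$ and $\pi$ agree on both classes. The product lies in internal degree at least $2\delta$, where $\psi$ is bijective, so the claim follows from (8).

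Thus $H(S)$ satisfies (R1) and (R2). For a linear nonzerodivisor $\ell$, the ring $S/\ell S$ is artinian of embedding dimension 4, and its Koszul homology algebra is $H(S)$. This proves Proposition 7. ∎

**Proof of Theorem 1(b).** Take $A$ from Proposition 6 and $S$ from Proposition 7. Since $k$ is infinite, $S$ has a linear nonzerodivisor $\ell$. With $R=S/\ell S$ we have $P_S=(1+t)P_R$, and (3) applies. ∎

## 6. Gorenstein rings in five variables

The following lemma is a standard application of Golod's construction; compare [Gu]. We include the proof.

**Lemma 8.** *Let $S$ be a standard graded algebra with homogeneous maximal ideal $\mathfrak m$. Let $\ell\in S_1$ be a nonzerodivisor and $\mathfrak a\subset\mathfrak m$ a homogeneous ideal. Put $G=S/\ell\mathfrak a$ and $P^S_{\mathfrak a}=\sum_i\dim\operatorname{Tor}_i^S(\mathfrak a,k)t^i$. Then*
$$P_G=\frac{P_S}{1-t^2P^S_{\mathfrak a}} .$$

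*Proof.* By the theorem of Gulliksen and Schoeller [Av1, §6.3], the minimal free resolution $F$ of $k$ over $S$ is a graded-commutative dg algebra in which odd elements square to zero. Choose $T\in F_1$ with $\partial T=\ell$, and put $\bar F=F\otimes_SG$.

Let $z\in F$ lift a cycle of positive degree in $\bar F$. Then $\partial z=\ell y$ with $y\in\mathfrak aF$, and $\partial y=0$ because $\ell$ is a nonzerodivisor. So $z-Ty$ is a cycle in $F$, hence a boundary. We can therefore choose a graded vector space $\mathcal Z\subset T\mathfrak a\bar F$ of cycles mapping isomorphically onto $H_+(\bar F)=\operatorname{Tor}^S_+(G,k)$. It satisfies
$$\mathcal Z^2=0,\qquad\mathcal Z\subset\mathfrak m\bar F,\qquad \mathcal Z(t)=tP^S_{\mathfrak a}(t).$$

Consider $\bigoplus_{j\ge0}\bar F\otimes\mathcal Z^{\otimes j}$, with the degree of each factor $\mathcal Z$ raised by one. Give it the differential
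$$\partial(y\otimes z_1\otimes\dots\otimes z_j)=\partial y\otimes z_1\otimes\dots\otimes z_j+(-1)^{|y|}\,yz_1\otimes z_2\otimes\dots\otimes z_j ,$$
where the second term is absent for $j=0$. This is a minimal complex of free $G$-modules.

Filter it by $j$. The first page of the spectral sequence is $\bigoplus_j(k\oplus\mathcal Z)\otimes\mathcal Z^{\otimes j}$. For $j\geq1$, its differential maps $k\otimes\mathcal Z^{\otimes j}$ isomorphically onto $\mathcal Z\otimes\mathcal Z^{\otimes(j-1)}$. So the complex resolves $k$, and counting ranks gives the formula. ∎

**Proof of Theorem 1(c).** Take $A$, $S$, $\ell$ and $R=S/\ell S$ as in the proof of part (b). Let $\omega$ be the canonical module of $S$.

Since $X$ is reduced, $S[1/\ell]$ is a Laurent polynomial ring over a product of fields. Hence $\omega[1/\ell]\cong S[1/\ell]$ as graded modules. Multiplying by a large power of $\ell$ identifies $\omega$, up to a shift, with a homogeneous ideal $\mathfrak a\subset\mathfrak m$ of finite colength.

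The ideal $\ell\mathfrak a$ is also isomorphic to $\omega$ up to a shift. So
$$G=S/\ell\mathfrak a$$
is artinian and Gorenstein [BH, 3.3.18]. It is standard graded, and it has embedding dimension 5 because $\ell\mathfrak a\subset\mathfrak m^2$.

The module $\omega/\ell\omega$ is the Matlis dual of $R$, up to a shift. Therefore $P^S_{\mathfrak a}=I_R$. Also $P_S=(1+t)^5p$, with $p$ as in Proposition 4. Since $A$ is deep, Lemma 8 together with (3) and (4) gives
$$\frac{(1+t)^5}{P_G(t)}=\frac{1+1/t}{A^!(t^3)}-\frac{A(-t^3)}t-tV(t)-t^6V(1/t)-t^8A(-t^{-3}).$$
Every term on the right except the first is a Laurent polynomial. By Proposition 6, $P_G$ encodes $N$. ∎
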